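\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}^2}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HM}{\widehat{HM}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Slice knots in an exotic $S^2\times S^2$}
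\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the set of smoothly slice knots can tell apart two smooth structures on a closed, simply connected $4$-manifold. Every knot is slice in $S^2\times S^2$. We construct a symplectic manifold homeomorphic to $S^2\times S^2$ in which an explicit knot bounds no smooth disk, in any homology class. The obstruction comes from a form of Seiberg--Witten simple type for manifolds and orbifolds with $b^+=1$.
\end{abstract}
\maketitle

\section{Introduction}

For a closed, oriented, smooth $4$-manifold $M$, put $M^\times=M\sm\mathring{B^4}$ and
\[
\mathrm{Slice}(M)=\{K\subseteq S^3=\partial M^\times\mid K\text{ bounds a smooth, properly embedded disk in }M^\times\}.
\]
The homology class of the disk is unrestricted. Norman and Suzuki proved that $\mathrm{Slice}(S^2\times S^2)$ contains every knot \cite{Nor,Suz}. At the other extreme, Marengon, Miller, Ray and Stipsicz found knots of arbitrarily large genus in $\CP^2$ \cite{MMRS}. They record as an open question whether $\mathrm{Slice}(M)$ can detect a change of smooth structure (see also \cite{MMP}). We answer this question for simply connected manifolds (Subsection~\ref{sub:main}), by combining an obstruction (Subsection~\ref{sub:obs}) with a construction (Subsection~\ref{sub:con}).

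\subsection{Slice knots and smooth structures}\label{sub:main}
Let $C$ be the $(26,1)$-cable of the right-handed trefoil $T_{2,3}$, and let $J=T_{2,5}\#C$.

\begin{theorem}\label{thm:main}
There is a smooth $4$-manifold $X$, homeomorphic to $S^2\times S^2$, in which $J$ is not slice. In particular, $\mathrm{Slice}(X)\neq\mathrm{Slice}(S^2\times S^2)$.
\end{theorem}

Exotic pairs have been detected by disks that are null-homologous \cite{MMP}, and by disks of prescribed self-intersection \cite{NQ}. For unrestricted disks, Lidman and Piccirillo distinguished two rational homology spheres with the same cohomology ring \cite{LP}; see \cite{Wue} for work towards making such a pair homeomorphic. Their manifolds have no rational second homology, so there is essentially one class to exclude.

In a closed, simply connected manifold with $b_2\geq2$ there are infinitely many classes. Moreover every knot bounds a locally flat disk \cite{KPRT}, so topological obstructions cannot suffice. We know of no earlier example of a closed, simply connected, indefinite $4$-manifold in which some knot is not slice. For the $K3$-surface this is a well-known problem \cite{MMP,MMRS,NQ}, and our method does not settle it.

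\subsection{Knots in a homology $S^2\times S^2$}\label{sub:obs}
When $b_1=0$ and $b^+=b^-=1$, the small-perturbation Seiberg--Witten invariant does not depend on the metric. It vanishes for $S^2\times S^2$.

\begin{theorem}\label{thm:obs}
Let $X$ be a closed, smooth $4$-manifold with the integral cohomology ring of $S^2\times S^2$. If the small-perturbation Seiberg--Witten invariant of $X$ is not identically zero, then $J$ is not slice in $X$.
\end{theorem}

The hard classes are $(1,-m)$ with $m$ large. In $S^2\times S^2$ every knot bounds a disk in each of them, and in $X$ the adjunction inequality allows them. We cap a disk for $T_{2,5}$ with a M\"obius band and collapse the resulting projective plane. This produces an orbifold with an extremal basic class of positive dimension, and Theorem~\ref{thm:mid} says that there is no such class.

\subsection{A smooth structure on $S^2\times S^2$}\label{sub:con}
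Theorem~\ref{thm:main} follows from Theorem~\ref{thm:obs} and the next result.

\begin{theorem}\label{thm:con}
There is a symplectic $4$-manifold homeomorphic to $S^2\times S^2$ whose small-perturbation Seiberg--Witten invariant is nonzero.
\end{theorem}

Exotic copies of $S^2\times S^2$ were announced in the preprint \cite{AP2}, and we claim no priority for their existence. We give a different construction in full, so that Theorem~\ref{thm:main} does not depend on that announcement.

\subsection*{Sources of the ideas}
He, Li and Wang recently proved the simple type conjecture for $b^+>1$, by relating a fixed locus in a moduli space to $U(1)\times U(1)$ Seiberg--Witten equations \cite{HLW}. That idea prompted Section~\ref{sec:mid}. We have not compared our equations with theirs, and we use none of their results. Cobordisms of non-abelian monopoles go back to \cite{PT,FL}, and the device of weakening the $U(1)$ coupling is from \cite{Zen}. Spin$^c$ structures which do not extend over a non-orientable surface were used in \cite{LRS}. The construction uses Symington's $3$-fold sum \cite{Sym}, as do the pinwheels of \cite{FS11}, and its fundamental group collapses by the kind of argument found in \cite{AP1,BK}.

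\section{Basic classes when $b^+=1$}\label{sec:basic}

For $\nu\geq5$, let $\Gamma=\Gamma_\nu$ be the binary dihedral group of order $4(\nu-2)$. We let it act on $\RR^4$ through $\mathrm{Spin}(4)$, by its standard representation $Q$ on positive spinors and trivially on negative spinors. Its characters are $1,\chi,\xi,\chi\xi$, where $\ker\chi$ is the cyclic subgroup of index two. We have $Q\otimes\chi\cong Q$, and every irreducible representation of dimension two has determinant $1$ or $\chi$.

Let $Z$ be a closed, connected, oriented $4$-manifold, or an orbifold with one singular point modelled on $\RR^4/\Gamma_\nu$. Let $Z^\circ$ be the complement of a cone neighbourhood of the singular point, if there is one. Then $\partial Z^\circ$ is the oriented link of the $D_\nu$ singularity. We call $Z$ \emph{admissible} if $H_1(Z^\circ;\Z)=0$ and $b^+(Z)=1$.

Line bundles and spin$^c$ structures on $Z$ correspond to those on $Z^\circ$. For admissible $Z$ we identify them with their Chern classes in the torsion-free group $H^2(Z^\circ;\Z)$. The \emph{character} $\psi$ of a spin$^c$ structure $c$ is the one by which $\Gamma$ acts on its negative spinors. By Kawasaki's theorem \cite{Kaw}, the Dirac operator has complex index $n(c)+1$, where
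\begin{equation}\label{eq:n}
n(c)=\frac{c^2-\sigma(Z)}8-1+\delta(\psi),\qquad
\delta(\psi)=\frac1{|\Gamma|}\sum_{\gamma\ne1}\left(\frac18-\frac{\psi(\gamma)+1/2}{2-\tr Q(\gamma)}\right).
\end{equation}
The values are $\delta(1)=-\nu/8$, $\delta(\chi)=1/2-\nu/8$ and $\delta(\xi)=\delta(\chi\xi)=0$. For a manifold the term $\delta$ is absent. The Seiberg--Witten moduli space has dimension $2n(c)$.

Call one component of the positive cone in $H^2(Z;\RR)$ \emph{forward} and the other \emph{backward}. Fix a metric and a forward self-dual harmonic form $\omega$. For a spin$^c$ connection $B$, let $\FF_B$ be the twisting curvature term in the Weitzenb\"ock formula, a traceless Hermitian endomorphism of $S^+$. Integration against $\omega$ is a linear functional $\langle\,\cdot\,\rangle$ on such endomorphisms, which we normalise by $\langle\FF_B\rangle=c\cdot\omega$. On solutions of
\[
D_B\phi=0,\qquad \FF_B=(\phi\phi^*)_0+\eta,
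\]
the number $r=\langle(\phi\phi^*)_0\rangle=c\cdot\omega-\langle\eta\rangle$ is constant, and its sign specifies the chamber. We write $\SW(c)$ for the invariant in the chamber $r<0$, so the invariant in the other chamber is $\pm\SW(-c)$. Put
\[
\B(Z)=\{c\mid \SW(c)\neq0\}.
\]
If $c\cdot\omega<0$, then $\SW(c)$ is the small-perturbation invariant, and so only finitely many such $c$ lie in $\B(Z)$. Also $c^2$ is bounded below on $\B(Z)$. It follows that
\begin{equation}\label{eq:bounded}
h\cdot c\ \text{ is bounded above on $\B(Z)$, for every backward class $h$.}
\end{equation}

Our main tool is the following theorem, proved in Section~\ref{sec:mid}.

\begin{theorem}\label{thm:mid}
Let $Z$ be admissible, and let $c\in\B(Z)$ have $n(c)>0$. Let $w\in H^2(Z^\circ;\Z)$ be such that $2w$ is not a sum of two elements of $\B(Z)$. If $Z$ is singular, assume that $c$ has character $\chi$ and that $w$ has character $\xi$ or $\chi\xi$. Then there is a nonzero $y\in H^2(Z^\circ;\Z)$ with
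\[
c+2y\in\B(Z),\qquad c-2y\in\B(Z),\qquad y^2+|w\cdot y|\geq0.
\]
\end{theorem}

By \eqref{eq:bounded}, the condition on $2w$ holds once a large backward class is added to $w$. We also need some standard facts.

\begin{lemma}\label{lem:rel}
Let $Z$ be an admissible manifold.
\begin{enumerate}
\item \cite{FS95} A class $(c,\eps)$ on $Z\#\bCP$ with $n(c,\eps)\geq0$ lies in $\B(Z\#\bCP)$ if and only if $c\in\B(Z)$.
\item \cite{FS95,OS00} Let $F\subseteq Z$ be an embedded surface of genus $g$ with $F^2<0$. If $c\in\B(Z)$ and $c\cdot F+F^2\geq2g$, then $c+2F\in\B(Z)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:glue}
Let $Z=W\cup_YP$ and $Z'=W\cup_YP'$ be admissible, where $W$ is a manifold, $Y=\partial P=\partial P'$ is a rational homology sphere, and $P,P'$ are negative definite with $b_1=0$. Let $c,c'$ be spin$^c$ structures which agree on $W$, with $n(c),n(c')\geq0$. Assume one of the following.
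\begin{enumerate}
\item $Y$ is an $L$-space.
\item $\HM(Y,c|_Y;\Q)$ has rank at most one in each degree below its top degree, and some extension of $c|_W$ to $Z$ or $Z'$ has $n>0$.
\end{enumerate}
Then $c\in\B(Z)$ if and only if $c'\in\B(Z')$.
\end{lemma}

\begin{proof}
This is the usual gluing argument; compare \cite{Mic}. A perturbation on $W$ in the chamber $r<0$ admits no reducibles. It therefore defines a linear functional $x_W$ on $\HM(Y,c|_Y;\Q)$, and
$\SW(c)=\pm x_W(U^{n(c)}\psi_P)$, where $\psi_P$ is the relative invariant of $P$ \cite[\S27]{KM}. Since $b_1(P)=b^+(P)=0$, the homogeneous element $\psi_P$ is not $U$-torsion \cite[\S39]{KM}. The proofs are unchanged by an orbifold point in the interior of $P$.

By additivity of the index, the nonzero elements $U^{n(c)}\psi_P$ and $U^{n(c')}\psi_{P'}$ have the same degree, which depends only on $c|_W$. In case (2) this degree contains a nonzero multiple of $U$, so it is not the top degree. In both cases the two elements are proportional.
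\end{proof}

\section{Slice disks in a homology $S^2\times S^2$}\label{sec:obs}

Let $X$ be as in Theorem~\ref{thm:obs}. Write its intersection form as $(a,b)\cdot(a',b')=ab'+a'b$, with $(1,1)$ forward, and put $v_0=(-2,-2)$. Every $v\in\B(X)$ has $v^2\geq8$.

\begin{lemma}\label{lem:unique}
The class $v_0$ lies in $\B(X)$, and every other element of $\B(X)$ is forward.
\end{lemma}

\begin{proof}
By hypothesis and conjugation symmetry, $\B(X)$ contains a backward class. Choose $c\in\B(X)$ maximising $v_0\cdot c$; it is backward. If $c\pm2y\in\B(X)$ and $y\neq0$, then $v_0\cdot y=0$, so $y^2<0$. Theorem~\ref{thm:mid}, with $w$ a large multiple of $v_0$, gives $n(c)=0$. Hence $c=v_0$. Every other backward characteristic class $v$ has $v_0\cdot v>v_0^2$.
\end{proof}

Suppose that a knot $K$ bounds a disk in $M^\times$ of class $\alpha$, with $\alpha^2=-N$. The union of the removed ball and a neighbourhood of the disk is the $(-N)$-trace of the mirror of $K$. Its complement $W$, the \emph{exterior} of the disk, has boundary $S^3_N(K)$. If $H_1(M)=0$ and $\alpha$ is primitive, then $H_1(W)=0$. We first restrict the possible classes.

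\begin{proposition}\label{prop:classes}
If $J$ bounds a disk of class $\alpha$ in $X^\times$, then either $\alpha^2\geq-24$, or $\alpha=(1,-m)$ with $m\geq13$, up to sign and interchange of the coordinates.
\end{proposition}

\begin{proof}
We may assume that $\alpha=(a,-b)$ with $1\leq a\leq b$, and we put $N=2ab$. The exterior $W$ is positive definite of rank one. Let $v$ be characteristic, with $|v\cdot\alpha|=N-2i$ for some $i\geq0$. The inequality of \cite[Theorem~9.6]{OS03} for $-W$ and the surgery formula of \cite{NW} give
\[
-v^2-\frac{(v\cdot\alpha)^2}N+1\ \leq\ -4d(S^3_N(J),i)=-\frac{(v\cdot\alpha)^2}{N}+1+8V_i(J).
\]
Thus $v^2\geq-8V_i(J)\geq-8V_0(J)$. The invariant $V_0$ is subadditive \cite{BCG} and unchanged by $(p,1)$-cabling \cite{Wu}, so $V_0(J)\leq2$. The class $v=(2,-6)$ has square $-24$, and so it must satisfy $|v\cdot\alpha|>N$. This says $(a-1)(b-3)<3$. If $a\geq2$, it follows that $N\leq24$.
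\end{proof}

To exclude these two cases we separate the summands of $J$. The mirror of $T_{2,5}$ is unknotted by changing two negative crossings. It therefore bounds a null-homologous disk in $(2\bCP)^\times$ which meets each exceptional sphere in two points. Likewise the mirror of $T_{2,3}$ bounds a null-homologous disk in $(\bCP)^\times$, and cabling gives one for the mirror of $C$. So a disk for $J$ of class $\alpha$ yields disks of class $\alpha$ for $C$ in $X\#2\bCP$ and for $T_{2,5}$ in $X\#\bCP$.

\begin{proposition}\label{prop:small}
The knot $J$ bounds no disk in $X^\times$ with $\alpha^2\geq-24$.
\end{proposition}

\begin{proof}
Suppose that it does. The number $j=26+\alpha^2$ is even and positive. Blow up $j$ points of the disk for $C$, to get a disk in a primitive class of square $-26$ in $X'=X\#2\bCP\#j\bCP$. Let $W$ be its exterior, and write classes on $X'$ as $(v;\,e_1,e_2;\,\eps_1,\dots,\eps_j)$. By tubing along the disk, we see that $W$ contains tori representing the first two exceptional classes, and spheres representing the differences of the other $j$.

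By \cite{Gor},
\[
Y=-S^3_{26}(C)=\Sigma(2,3,155)\,\#\,S^3_{-26}(\text{unknot}).
\]
The reduced part of $HF^+(-\Sigma(2,3,155))$ lies in the degree of the bottom of the tower \cite[\S8]{OS03}. By duality and \cite{KLT}, $Y$ satisfies the rank condition of Lemma~\ref{lem:glue}(2).

The Brieskorn sphere $\Sigma(2,3,155)$ is $(-1/26)$-surgery on the left-handed trefoil. It is obtained from $\Sigma(2,3,5)$ by $(-1)$-surgery on $25$ parallel curves, so it bounds a simply connected manifold with form $\Lambda=-E_8\oplus25\langle-1\rangle$. Let $P$ be the boundary sum of this manifold with the disk bundle over $S^2$ of Euler number $-26$, and let $Z=W\cup_YP$.

The only square roots of $1$ modulo $26$ are $\pm1$. Hence $H_2(W)\oplus\langle-26\rangle$ has a unique unimodular overlattice, up to the sign of the last summand. We may therefore identify $H^2(Z)=H^2(X')\oplus\Lambda$ compatibly with restriction to $W$. Then
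\[
n(u,\gamma)\leq n(u)+1,
\]
with equality for a suitable characteristic $\gamma=\gamma_0$. Put $u_0=(v_0;\,1,1;\,1,-1,\dots,1,-1)$. By Lemmas~\ref{lem:rel}(1) and \ref{lem:glue}(2), the class $c=(u_0,\gamma_0)$ lies in $\B(Z)$, and $n(c)=1$.

Apply Theorem~\ref{thm:mid} with $w$ a large multiple of $v_0$. The resulting $y$ has $v_0\cdot y\neq0$, because $v_0^\perp$ is negative definite. We may assume that $v_0\cdot y>0$. Write $c\pm2y=(u_\pm,\gamma_\pm)$ and $u_+=(v;e_1,e_2;\eps_1,\dots,\eps_j)$. Then $n(u_\pm)\geq-1$ and $v_0\cdot v>8$.

If $n(u_+)\geq0$, then the same two lemmas give $v\in\B(X)$, contrary to Lemma~\ref{lem:unique}. So $n(u_+)=-1$. If some $|e_i|\geq3$ or some $|\eps_i-\eps_k|\geq4$, apply Lemma~\ref{lem:rel}(2) in $Z$ to the corresponding torus or sphere. This raises $n(u_+)$ without changing $v$, and we get the same contradiction. Hence
\[
u_0\cdot u_+=v_0\cdot v-(e_1+e_2)-\sum_{i=1}^{j/2}(\eps_{2i-1}-\eps_{2i})>8-2-j=u_0^2 .
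\]
As $u_-=2u_0-u_+$, this gives $u_-^2<u_+^2$. So $n(u_-)<-1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:large}
The knot $J$ bounds no disk in $X^\times$ of class $\alpha=(1,-m)$ with $m\geq13$.
\end{proposition}

\begin{proof}
Suppose that it does, and put $N=2m$. Take the disk for $T_{2,5}$ in $X'=X\#\bCP$, and let $W$ be its exterior. The mirror of $T_{2,5}$ bounds a M\"obius band with surface framing $-10$. With the disk, this gives a projective plane $R$ inside the trace, of class $\alpha$ modulo $2$ and normal Euler number $10-N$. The exterior $Z^\circ$ of $R$ has the same boundary as the disk bundle over $\mathbb{RP}^2$ of Euler number $N-10$. This boundary is the link of $D_\nu$ with $\nu=N-8$ \cite{Neu}. Let $Z$ be the orbifold obtained by coning it off.

Since $\alpha\not\equiv0\bmod 2$, we have $H_1(Z^\circ)=0$, and $H_2(Z^\circ)$ consists of the classes which pair evenly with $\alpha$. So $Z$ is admissible and $H^2(Z^\circ)=H^2(X')+\Z\frac\alpha2$. Its spin$^c$ structures are the classes $u$ and $u+\alpha$, with $u$ characteristic on $X'$.

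Exactly two spin$^c$ structures on $\partial Z^\circ$ extend over the neighbourhood of $R$. That neighbourhood is a rational ball, so they have $\delta=0$ (compare \cite{LRS}). Thus the classes $u$ have character $\xi$ or $\chi\xi$, and $n(u)$ is the same on $Z$ as on $X'$. The classes $u+\alpha$ have character $1$ or $\chi$, and the integrality of \eqref{eq:n} decides which. If $u\cdot\alpha=N-2s$, then
\begin{equation}\label{eq:twisted}
n(u+\alpha)=n(u)+\lceil1-s/2\rceil,\qquad n(u+2\alpha)=n(u)-s,
\end{equation}
and $u+\alpha$ has character $\chi$ exactly when $s$ is odd.

Now $u_0=(v_0;1)$ has $s=1$. So $c=u_0+\alpha$ has character $\chi$ and $n(c)=1$. The classes $c$ and $u_0$ agree on $W$, and $S^3_N(T_{2,5})$ is an $L$-space. Hence $c\in\B(Z)$ by Lemma~\ref{lem:glue}(1). Let $h=(-1,-m;0)$, a backward class orthogonal to $\alpha$. Apply Theorem~\ref{thm:mid} with $w=Mh+\alpha/2$ and $M$ large.

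Suppose first that $h\cdot y=0$. Then $y=k\alpha/2+(0,0;e)$ and
\[
y^2+|w\cdot y|=-\tfrac N4(k^2-|k|)-e^2,
\]
so $y=\pm\alpha/2$. But $c+\alpha=u_0+2\alpha$ has $n=-1$, so it is not in $\B(Z)$.

We may therefore assume that $h\cdot y>0$. No class on $X'$ with $n\geq0$ agrees with $c+2y$ on $W$. Indeed, by Lemmas~\ref{lem:glue}(1) and \ref{lem:rel}(1) such a class would give $v\in\B(X)$ with $h\cdot v>h\cdot v_0$, contrary to Lemma~\ref{lem:unique}. Hence $c+2y=u+\alpha$ with $n(u)<0$ and $n(u+2\alpha)<0$. By \eqref{eq:twisted} this forces $|s|\leq1$ and $n(c+2y)=0$. In particular $y\in H^2(X')$ and $y\cdot\alpha=1-s\in\{0,1,2\}$. The classes $c\pm2y$ have the same character, $1$ or $\chi$, so \eqref{eq:n} gives
\[
c\cdot y=n(c+2y)-n(c-2y)\leq0,\qquad 2+y^2\geq n(c+2y)+n(c-2y)\geq0.
\]
Write $y=(-a,-b;e)$. From $ma-b\in\{0,1,2\}$ and $ma+b>0$ we get $a,b\geq1$. Then $c\cdot y=2(a+b)+y\cdot\alpha-e\leq0$ gives $e\geq2(a+b)$. So $y^2=2ab-e^2<-2$, a contradiction.
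\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
Combine Propositions~\ref{prop:classes}, \ref{prop:small} and \ref{prop:large}.
\end{proof}

\begin{remark}
The proof works with $26$ replaced by $2p$ for any prime $p\geq13$. So infinitely many knots fail to be slice in $X$.
\end{remark}

\section{Monopoles with two spinors}\label{sec:mid}

In this section we prove Theorem~\ref{thm:mid}. Write $n=n(c)$. In the singular case, name the characters so that $w$ has character $\xi$. We will build a compact oriented $1$-manifold whose boundary is counted by a nonzero multiple of $\SW(c)^2$.

Fix connections on the spin$^c$ structure $c$, with spinor bundles $S^\pm$, and on the line bundle $L$ with class $w$. A \emph{bundle} will mean a Hermitian rank two orbibundle $E$ with an isomorphism $\det E\cong L$. Put $\kappa(E)=c_2(E)-w^2/4$ and $E_0=\C\oplus L$. We only consider bundles with $\kappa(E)\leq\kappa(E_0)$.

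Fix $p>4$. A \emph{configuration} on $E$ is a tuple $x=(A,a,\Phi_1,\Phi_2,\zeta)$ of class $L^p_1$. Here $A$ is a unitary connection on $E$ inducing the given one on $L$, $a$ is a coclosed imaginary $1$-form, $\Phi_1$ is a section of $S^+\otimes E$, $\Phi_2$ is a section of $S^+\otimes E\otimes L^{-1}=S^+\otimes E^*$, and $\zeta\in\C$. The gauge group consists of the automorphisms of determinant one.

Let $\mu(\Phi)$ be the component of $\Phi\Phi^*$ which is traceless in both factors, and let $\tau(\Phi)=(\tr_E\Phi\Phi^*)_0$. Let $\FF^0_A$ and $\FF_a$ be the terms contributed to the Weitzenb\"ock formula by the traceless curvature of $A$ and by $da$. Fix a smooth $\eta$ with $\langle\eta\rangle=1$. For $0<t\leq1$ and an integer $d\geq1$, both chosen later, put
\[
\cS(x)=\bigl(D_{A+a}\Phi_1,\ \ D_A\Phi_2,\ \ \FF_A^0-\mu(\Phi_1)-\mu(\Phi_2),\ \ \FF_a-t\tau(\Phi_1)-\eta,\ \ \zeta^d\bigr).
\]
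The variable $\zeta$ only serves to kill a torsion obstruction in Lemma~\ref{lem:abelian}.

The torus $\TT=(S^1\times S^1)/\pm1$ acts on gauge classes by scaling $\Phi_1$ and $\Phi_2$. Call $x$ \emph{nondegenerate} if neither $\Phi_i$ vanishes identically. The gauge group acts freely on such configurations. A nondegenerate gauge class has trivial stabiliser in $\TT$ unless it is \emph{abelian}, meaning that $A$ splits $E$ into line bundles and each $\Phi_i$ lies in one summand.

We say that $x_i$ \emph{converges weakly} to $x$, which may lie on another bundle, if outside a finite set there are bundle isomorphisms under which $x_i\to x$ weakly in $L^p_{1,\mathrm{loc}}$.

\begin{lemma}\label{lem:compact}
A bound on $\|\cS(x)\|_\infty$ gives a bound on $\|\Phi_1\|_\infty+\|\Phi_2\|_\infty$. This bound is independent of the bundle, and if $\Phi_2=0$ it is also independent of $t$. A sequence on $E_0$ with $\|\cS(x_i)\|_\infty$ bounded has a subsequence converging weakly to a configuration on a bundle $E$. Either $\kappa(E)<\kappa(E_0)$, or $E=E_0$ and the exceptional finite set is empty.
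\end{lemma}

\begin{proof}
Put $\Phi=(\Phi_1,\Phi_2)$. In the sum of the two Weitzenb\"ock formulae, paired with $\Phi$, the terms of order zero are
\[
|\mu(\Phi_1)+\mu(\Phi_2)|^2+t|\tau(\Phi_1)|^2+O(|\Phi|^2).
\]
We claim that the quartic part is positive definite. Regard $\mu$ as a real $3\times3$ matrix. For a spinor with singular values $\lambda_1,\lambda_2$ it is, in suitable oriented frames, a fixed positive multiple of
$\mathrm{diag}(2\lambda_1\lambda_2,\,-2\lambda_1\lambda_2,\,\lambda_1^2+\lambda_2^2)$.
So $\mu$ vanishes only at zero, and $\det\mu\leq0$. If $\tau(\Phi_1)=0$ and $\Phi_1\neq0$, then $\lambda_1=\lambda_2$ and $\det\mu(\Phi_1)<0$, whence $\mu(\Phi_1)\neq-\mu(\Phi_2)$. This proves the claim. When $\Phi_2=0$ the term with $t$ is not needed.

Now pair the Weitzenb\"ock formula with $(1-k/|\Phi|)_+\Phi$, for $k$ large. Since $D\Phi$ is bounded, Kato's inequality gives
\[
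\|(|\Phi|-k)_+\|^2_{L^2_1}\leq \mathrm{const}\cdot\mathrm{vol}\{|\Phi|>k\}.
\]
Stampacchia's iteration then bounds $\sup|\Phi|$.

Thus $a$ is bounded in $L^p_1$ and $F_A^+$ in $L^\infty$, and on $E_0$ the Chern--Weil formula bounds $F_A$ in $L^2$. The remaining statements are Uhlenbeck's compactness and removable singularity theorems for connections with bounded $F^+$ \cite{Uhl}, \cite[\S3]{Kro}, applied equivariantly near the singular point. The bounded spinors extend over the exceptional points by elliptic regularity. As $F^+$ does not concentrate, each point of concentration lowers $\kappa$.
\end{proof}

Every solution of $\cS=0$ has $t\langle\tau(\Phi_1)\rangle=-1$. By Lemma~\ref{lem:compact}, for small $t$ \emph{every solution is nondegenerate}. We assume from now on that $t$ is this small.

\begin{lemma}\label{lem:index}
Modulo gauge, $\cS$ has index $8n+1$ on $E_0$. If $E$ arises in Lemma~\ref{lem:compact} and $\kappa(E)<\kappa(E_0)$, then the index on $E$ is at most $8n-3$.
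\end{lemma}

\begin{proof}
On a manifold, the equations for $A$ and $a$ contribute $-2w^2-6$ and $-1$. The Dirac operators split into those of $c,c,c+2w,c-2w$, and contribute $8(n+1)+2w^2$. The total is $8n+1$. Lowering $\kappa$ by one changes it by $-8+2+2$.

In the singular case put $q=\tr Q$. In Kawasaki's formula, an element $\gamma\neq1$ contributes $|\Gamma|^{-1}$ times
\[
\frac{q\,(|\tr\rho|^2-1)}{2-q}\qquad\text{and}\qquad-\frac{\psi\tr\rho}{2-q}
\]
to the anti-self-duality index and to the complex Dirac index, respectively. Here $\rho$ is the isotropy representation of the bundle, and $\psi$ is $\chi$ for $\Phi_1$ and $\chi\xi^{-1}$ for $\Phi_2$. On $E_0$ we have $\rho=1\oplus\xi$. The first index is then corrected by $2-\nu/2$, and by \eqref{eq:n} the real Dirac contribution is corrected by $\nu/2-2$. The total is again $8n+1$.

The isotropy representation $\rho'$ of $E$ has determinant $\xi$, so it is reducible. It is therefore $1\oplus\xi$ or $\chi\oplus\chi\xi$. Define a class function $K$ on $\Gamma$ by
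\[
(2-q)K=\tr\rho-\tr\rho',\qquad K(1)=|\Gamma|\bigl(\kappa(E_0)-\kappa(E)\bigr),
\]
and write $K_\psi=\langle K,\psi\rangle$. In passing from $E_0$ to $E$, the complex Dirac indices rise by $K_\chi$ and $K_{\chi\xi}$. The anti-self-duality index falls by
$\langle qK,\rho+\rho'\rangle=2\langle K,\rho+\rho'\rangle$.

If $\rho'=\rho$, then each $K_\psi$ equals $\kappa(E_0)-\kappa(E)$. This is a positive integer, and the total index falls by four times this number. If $\rho'=\chi\oplus\chi\xi$, pair the defining relation with $1-\chi$ and with $\xi-\chi\xi$. As $q\chi=q$, we get $K_1=K_\chi+1$ and $K_\xi=K_{\chi\xi}+1$. So the total index falls by $4+2K_\chi+2K_{\chi\xi}$.

It remains to show that $K_\chi,K_{\chi\xi}\geq0$. Let $D_i$ be either Dirac operator along the sequence, and let $D$ be its limit. Adjoin $k$ linear functionals, supported away from the exceptional set, to get an injective operator $\widetilde D$ with values in $L^2\oplus\C^k$. Define $\widetilde D_i$ likewise.

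Since $F^+$ is bounded, the Weitzenb\"ock formula controls the $L^2_1$ and $L^4$ norms of a spinor $\phi$ by $\|\phi\|_2+\|D_i\phi\|_2$. So $L^2$ mass cannot concentrate, and the $\widetilde D_i$ are uniformly bounded below. Cutting off elements of $\ker\widetilde D^*$ near the exceptional set gives a space of the same dimension on which $\widetilde D_i^*$ is arbitrarily small. Hence $\dim\operatorname{coker}\widetilde D_i\geq\dim\operatorname{coker}\widetilde D$, that is, $\ind D_i\leq\ind D$.
\end{proof}

Next we need perturbations which survive weak limits. A \emph{tame section} assigns to each configuration $x$, on each bundle $E$, a section $s(x)$ of a tensor bundle built from $E$ and fixed bundles on $Z$. We require it to be
\begin{itemize}
\item natural under bundle isomorphisms, and uniformly bounded in $L^\infty$;
\item smooth as a map to $L^p_1$ for each $E$, with all derivatives bounded on bounded sets;
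\item continuous in $L^2$ under weak convergence.
\end{itemize}
A \emph{tame function} is a scalar function of $x$ with the corresponding properties. Fixed smooth sections are tame, and so are $\Phi_i/(1+|\Phi_i|^2)^{1/2}$ and the analogous truncations of $a$ and $\zeta$. Tameness is preserved by smooth natural pointwise operations and by integration of scalars over $Z$.

Tameness is also preserved by $G_A=(\nabla_A^*\nabla_A+1)^{-1}$. Indeed, $G_A$ does not increase the sup norm. Along a weakly convergent sequence, any limit of $G_{A_i}s(x_i)$ is a bounded $L^2_1$ solution of the limiting equation off a finite set. Points have zero capacity, so this limit is $G_As(x)$.

\begin{lemma}\label{lem:tame}
At a nondegenerate configuration, the values of tame sections are dense in $L^p$. Tame functions separate nondegenerate gauge classes.
\end{lemma}

\begin{proof}
We first show that a bounded measurable bundle map $u\colon E\to E'$ with $uG_A=G_{A'}u$ is parallel. It preserves form domains, so it is of class $L^2_1$, and
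\[
\beta(s,s')=\int\langle\nabla(us),\nabla s'\rangle-\langle\nabla s,\nabla(u^*s')\rangle
\]
vanishes identically. For a real function $f$ we have
$\beta(s,fs')-\beta(fs,s')=2\int\langle(\nabla_{\operatorname{grad}f}u)s,s'\rangle$. Hence $\nabla u=0$.

The closure in $L^2(E)$ of the values of tame sections at $x$ is nonzero, and is preserved by functions on $Z$ and by $G_A$. The orthogonal projection onto it is therefore a parallel endomorphism of $E$. This closure is also preserved by the antilinear maps given by sections of $L=\det E$, which send a line to its orthogonal complement. So the projection is the identity. Truncation and tensor products now give density in $L^p$ for all tensor bundles.

Suppose that all tame functions agree at $x$ and $x'$. Then $s(x)\mapsto s(x')$ extends to a unitary map $L^2(E)\to L^2(E')$, which commutes with functions and intertwines $G_A$ with $G_{A'}$. It is thus a parallel isomorphism. Testing against further tame functions shows that it preserves the determinants and the spinors, and that $a=a'$ and $\zeta=\zeta'$.
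\end{proof}

A \emph{perturbation} is a $\TT$-equivariant tame section of the target of $\cS$ which vanishes on degenerate configurations. Lemma~\ref{lem:tame} has the following consequence. Let $\mathcal K$ be a nondegenerate $\TT$-orbit, or a $\TT$-invariant set of abelian gauge classes which is bounded in $L^p_1$ and compact in $C^0$. Let $\pi_0$ be a bounded, continuous, equivariant section over $\mathcal K$ which vanishes near the degenerate classes. Then
\begin{equation}\label{eq:approx}
\text{$\pi_0$ is a uniform $L^p$ limit on $\mathcal K$ of perturbations $\pi$ with $\|\pi\|_\infty\leq\|\pi_0\|_\infty+1$.}
\end{equation}
To see this, approximate $\pi_0$ at each point and patch with a partition of unity made of tame functions. Then cut off near the degenerate classes, truncate pointwise, and average over $\TT$.

We turn to the abelian configurations. Write $E=L_y\oplus L_{w-y}$, where the subscripts are Chern classes and $\Phi_1=\phi_1$ lies in $S^+\otimes L_y$. The condition $\kappa(E)\leq\kappa(E_0)$ reads
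\begin{equation}\label{eq:level}
y^2-w\cdot y\geq0 .
\end{equation}
The spinor $\phi_1$ has class $c_1=c+2y$. In \emph{type I} the spinor $\Phi_2=\phi_2$ lies in $S^+\otimes L_y^*$ and has class $c_2=c-2y$. In \emph{type II} it lies in the other summand and has class $c_2=c_1-2w$. A choice of $y$ and of a type is a \emph{sector}. The \emph{main sector} is that of type I with $y=0$. Modulo gauge and $\TT$, the nondegenerate part of a sector has the homotopy type of $\CP^\infty\times\CP^\infty$.

\begin{lemma}\label{lem:abelian}
Suppose that the conclusion of Theorem~\ref{thm:mid} fails. Then there are $t$, $d$ and a perturbation $\pi$ such that all abelian zeros of $\cS+\pi$ lie in the main sector. This remains true after a small change of $\pi$. The virtual class of the zero set in the main sector is $\pm d\,\SW(c)^2[\CP^n\times\CP^n]$.
\end{lemma}

\begin{proof}
Ignore $\zeta$ at first, and put $\tau_i=(\phi_i\phi_i^*)_0$. In a sector, $A$ and $a$ amount to two spin$^c$ connections $B_1,B_2$. The equations become $D_{B_i}\phi_i=0$ and
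\[
\begin{pmatrix}\FF_{B_1}\\ \FF_{B_2}\end{pmatrix}
=\begin{pmatrix}t+\frac12&\mp\frac12\\[2pt] \mp\frac12&\frac12\end{pmatrix}
\begin{pmatrix}\tau_1\\ \tau_2\end{pmatrix}
+\begin{pmatrix}\eta_1\\ \eta_2\end{pmatrix},
\]
for fixed $\eta_i$, with the upper sign in type I. On solutions, the numbers $r_i=\langle\tau_i\rangle$ are given by
\[
r_1=-1/t,\qquad \pm r_2=-1/t-2(2y-w)\cdot\omega .
\]
Choose $t$ so that $r_2$ is never zero. By \eqref{eq:bounded} we can also take $t$ so small that $\SW(c_1)=0$ whenever $\pm r_2>0$.

Deform the matrix linearly to the identity, and adjust the $\eta_i$ to keep $r_1,r_2$ fixed. The matrix stays positive definite, so the estimate of Lemma~\ref{lem:compact} persists, and no degenerate solutions appear. The virtual class is therefore the product of two Seiberg--Witten classes.

If $\pm r_2>0$, this product is zero. Otherwise its coefficient is, up to sign, $\SW(c+2y)\SW(c-2y)$ in type I and $\SW(c_1)\SW(2w-c_1)$ in type II. The second coefficient vanishes by the hypothesis on $w$. The first vanishes for $y\neq0$, by \eqref{eq:level} and our supposition.

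By \eqref{eq:level} and the bound on $F^+$, only finitely many sectors contain solutions. Consider one of these, other than the main sector. Work in Coulomb gauge, on a large ball containing all solutions, and solve for the high Fourier modes in terms of the low ones. This Lyapunov--Schmidt reduction gives an equivariant map $f$ between finite-dimensional spaces of smooth sections, whose zeros are the solutions.

Remove the sets $\|\phi_i\|<\eps$ from the finite-dimensional ball and divide by the torus. Then $f$ becomes a section of an oriented vector bundle over a compact manifold $\Omega$, and it is nonzero on $\partial\Omega$. The manifold $\Omega$ has the homotopy type of a product of two complex projective spaces.

If enough modes are kept, we are in the metastable range. The only obstruction to extending $f|_{\partial\Omega}$ without zeros is then the normal bordism class of the zero set \cite[\S3]{Kos}. The normal bordism group is rationally the homology of $\Omega$, so this class has finite order. Adjoining $\zeta\mapsto\zeta^d$ on the unit disk multiplies it by $d$. Choose $d$ to kill the obstructions in all these sectors.

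We obtain a bounded, continuous, equivariant section $\pi_0$, of finite rank and vanishing near the degenerate classes, such that $\cS+\pi_0$ has no zeros in these sectors. It is a function of $\zeta$ and the low modes, cut off outside a $C^0$ ball in which the high modes are uniquely determined. Put $\pi_0=0$ on all other sectors.

Let $\mathcal K$ be the set of abelian classes with $\|\cS\|_\infty\leq\|\pi_0\|_\infty+2$. It meets finitely many sectors, and it is bounded in $L^p_1$ and compact in $C^0$. Approximate $\pi_0$ on $\mathcal K$ as in \eqref{eq:approx}. Every abelian zero of $\cS+\pi$ lies in $\mathcal K$. If arbitrarily good approximations had zeros outside the main sector, then a limit of these would be a zero of $\cS+\pi_0$, which is impossible. The same argument allows a small change of $\pi$.

Finally, in the main sector the homotopy $\cS+s\pi$, $0\leq s\leq1$, has a compact, nondegenerate zero set. The equation for $\zeta$ supplies the factor $d$.
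\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mid}]
Suppose that the conclusion fails, and take $t,d,\pi$ from Lemma~\ref{lem:abelian}. Add $4n-1$ complex equations $f_k(x)=0$, where the $f_k$ are tame functions. We take $2n$ of them of weight $(1,1)$ for the torus and $2n-1$ of weight $(0,2)$; this is where we use $n>0$.

By \eqref{eq:approx}, applied to single orbits and also to functions of these weights, the available variations are dense in the stabiliser-invariant part of the target at each nondegenerate point. The configuration spaces are separable, so countably many variations suffice. Form a Banach space of rapidly convergent sums of these, and apply the Sard--Smale theorem. We may then assume that the non-abelian zeros on every bundle are regular, and that the abelian zeros are regular within the main sector.

Let $\mathcal M$ be the zero set on $E_0$, modulo gauge and $\TT$. By Lemma~\ref{lem:index}, its non-abelian part is a manifold of dimension
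\[
(8n+1)-2-2(4n-1)=1 .
\]
A weak limit of points of $\mathcal M$ solves the same equations, by tameness, and so it is nondegenerate. It cannot lie on a bundle with smaller $\kappa$, since there the non-abelian zero set has negative dimension and there are no abelian zeros. By Lemma~\ref{lem:compact} and elliptic estimates, $\mathcal M$ is compact.

The determinant line of the problem is orientable. The Dirac operators are complex, and gauge transformations preserve the orientation of the anti-self-duality complex \cite{Don}. In the singular case the stabiliser of $1\oplus\xi$ in $SU(2)$ is connected. So each gauge transformation is homotopic to one which is trivial near the singular point, and the same conclusion follows by excision.

On the main sector, the functions of weight $(0,2)$ vanish, and those of weight $(1,1)$ are sections of $\mathcal O(1,1)$. Hence the abelian points of $\mathcal M$ form a finite set with signed count
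\[
\pm\, d\binom{2n}{n}\SW(c)^2\neq0 .
\]
At each of them the stabiliser is the circle of pairs $(z,z^{-1})$. It acts by $z^{\pm2}$ on all off-diagonal variables and equations, and on the equations of weight $(0,2)$. Use this action to make the normal part of the linearisation complex; it then has complex index one.

Near an abelian point, $\mathcal M$ is therefore the quotient of the zero set of a circle-equivariant map $\C^{k+1}\to\C^k$. Its link is the zero set of a section of $\mathcal O(1)^{\oplus k}$ over $\CP^k$, which has signed count one. The main sector is connected, so these orientations agree with the global one up to a single sign.

Removing small neighbourhoods of the abelian points thus leaves a compact oriented $1$-manifold whose boundary has nonzero signed count. This is a contradiction.
\end{proof}

\section{An exotic $S^2\times S^2$}\label{sec:con}

We recall the $3$-fold sum \cite{Sym}. Let $M$ be a closed symplectic $4$-manifold, possibly disconnected. Let $D\subseteq M$ consist of three disjoint pairs $(S_i,T_i)$, $i\in\Z/3$, of symplectic tori, where $S_i$ and $T_i$ meet orthogonally in one point, the \emph{node}. Assume that $T_i$ and $S_{i+1}$ have equal areas, and that $T_i^2+S_{i+1}^2=-1$.

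Replacing each torus by its normal circle bundle gives a symplectic manifold with corners $M^\circ$. Near each corner it is the product of $T^2$ with a quadrant, in action-angle coordinates. Identify the three quadrants with the sectors of $\RR^2$ between the rays through $(1,0)$, $(0,1)$ and $(-1,-1)$. This glues the faces in pairs near a common torus $O$. The condition on self-intersections says that the gluing extends to fibre-reversing isomorphisms of the faces. These may cover any area-preserving maps $T_i\to S_{i+1}$ which are standard near the nodes.

The result is a closed symplectic manifold $X_0$. A section of its canonical bundle which is circle-invariant near the faces corresponds to a section of $K_M\otimes\mathcal O(D)$. Hence
\begin{equation}\label{eq:sum}
\chi(X_0)=\chi(M\sm D),\qquad K_{X_0}\cdot[\omega]=(K_M+D)\cdot[\omega].
\end{equation}
The fibres of any two of the three faces generate $\pi_1(O)$.

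\emph{Luttinger surgery} on a Lagrangian torus, along a curve in it, reglues a neighbourhood of the torus so as to kill the product of the meridian and the Lagrangian push-off of the curve. The result is symplectic \cite{ADK}, with the same $\chi$ and $K\cdot[\omega]$ \cite{HL}.

Let $\Sigma$ be a torus with one boundary circle, based on the boundary. Let $a_1,a_2$ and $b_1,b_2$ be standard simple loops generating the fundamental groups of the two factors of $\Sigma\times\Sigma$. The next lemma is a version of a calculation in \cite{BK}.

\begin{lemma}\label{lem:BK}
Two Luttinger surgeries in $\Sigma\times\Sigma$, along curves parallel to $b_1$ and $a_1$, give a manifold whose fundamental group is generated by $a_2$ and $b_2$, and in which $a_1$ and $b_1$ are null-homologous.
\end{lemma}

\begin{proof}
Write the first factor as an annulus $S^1\times[0,3]$, with $a_1=S^1\times\{0\}$, together with a band traversed by $a_2$. Let $b_i'$ be a parallel copy of $b_i$ which misses $b_i$ and crosses the other generator once, near the base point. Use the tori $S^1\times\{i\}\times b_i'$ for $i=1,2$.

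Let $\bar b_i$ be the copy of $b_i$ at level $3$; it is the conjugate of $b_i$ by $a_2^{\pm1}$. In the complement of the tori, $b_1$ and $\bar b_2$ can both be moved to level $3/2$. So by van Kampen's theorem $a_1,a_2,b_1,b_2$ generate the group of the complement.

Base the first torus along the short end of $b_2$. The push-off of $b_1'$ is then $b_1$, and the meridian is $\bar b_2b_2^{-1}$ or $b_2^{-1}\bar b_2$, up to inversion. The surgery therefore makes $b_1$ a commutator of $a_2^{\pm1}$ and $b_2^{\pm1}$. In the same way, surgery on the second torus along $S^1$ makes $a_1$ a commutator of $a_2^{\pm1}$ and $b_1^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:con}]
\emph{The pieces.} In $T^4=\RR^4/\Z^4$, with coordinates $x_1,x_2,y_1,y_2$, consider the tori
\[
H=\{y=0\},\quad V=\{x=0\},\quad S=\{y_1=2x_1,\ y_2=x_2\},\quad T=\{y_1=\tfrac12,\ y_2=x_2+\tfrac12\}.
\]
The tori $H,V,S$ pass through the origin. The only other intersection points are $(\frac12,0,0,0)\in H\cap S$ and $(0,0,\frac12,\frac12)\in T\cap V$. Put
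\[
\omega=\lambda\,dx_1\wedge dx_2+dy_1\wedge dy_2-f(y_1)\,dy_1\wedge dx_2,
\]
where $f$ is a bump function supported near $\frac14$, with integral $1-\eps/2$. For large $\lambda$ the four tori are symplectic and meet positively. The areas of $S$ and $T$ are $\lambda+\eps$ and $\lambda$.

Near the origin, $\omega$ is K\"ahler in the coordinates $x_1+ix_2$ and $y_1/2+iy_2$, and $H,V,S$ are complex lines. For small $\eps$, blow up the origin with weight $\eps$, and call the result $M_1$. Now $H,V,S$ have square $-1$, the torus $T$ has square $0$, and $S$ and $T$ have equal areas. A small isotopy near the two nodes makes them orthogonal \cite{Gom}. Fix a small $\delta>0$; we arrange that these changes take place in balls of radius much less than $\delta$.

Let $M_2=H'\times V'$ be a product of tori with the areas of $H$ and $V$. We form the $3-$fold sum $X_0$ of $M_1\sqcup M_2$ along the pairs $(H,S)$, $(T,V)$ and $(V',H')$. By \eqref{eq:sum}, $\chi(X_0)=3+1=4$ and $K\cdot[\omega]>0$.

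\emph{The gluing maps.} Write $a_i$ and $b_i$ for the classes of the $x_i$- and $y_i$-circles. Translation in the direction $\partial_{x_2}+\partial_{y_2}$ is a symplectic circle action on
\[
U=\{|x_1|>\delta,\ |y_1|>\delta\}\subseteq M_1,
\]
where $|\cdot|$ is the distance to $0$ in $\RR/\Z$. It preserves $S$ and $T$, and its orbits have class $a_2+b_2$. The invariant Lagrangian annulus
\[
\{x_1=\tfrac14,\ y_1=\tfrac12,\ 0\leq y_2-x_2\leq\tfrac12\}
\]
joins $S$ to $T$. Choose the gluing of the faces of $S$ and $T$ so that:
\begin{itemize}
\item it is equivariant near the circles $x_1=\frac14$, and matches the two ends of the annulus;
\item up to isotopy, it takes the segment $\{x_2=0,\ \frac14\leq x_1\leq\frac12\}$ of $S$ to the segment $\{x_2=0,\ \frac14\leq x_1\leq1\}$ of $T$;
\item it takes the class $a_1+2b_1$ on $S$ to the class $a_1+(a_2+b_2)$ on $T$.
\end{itemize}
The last condition is arranged by a Dehn twist along an orbit which misses the segment. The annulus closes up to an invariant torus $\Pi_1$. It lies in a level set of the local moment map, so it can be smoothed to be Lagrangian.

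Consider the circles
\[
\{x_1=\tfrac12+2\delta,\ y_1=-2\delta,\ y_2=0\}\quad\text{and}\quad\{x_1=-2\delta,\ x_2=0,\ y_1=\tfrac12+2\delta\}
\]
in $U$. Push them into the faces of $H$ and $V$, and join them to a base point $o\in O$ by paths in those faces near the nodes. They become lifts of simple loops in the punctured tori. Glue the faces of $H$ and $V$ to those of $M_2^\circ=\Sigma\times\Sigma$ so that these two loops become $a_2$ and $b_2$, and so that the classes $a_1,b_1$ on the tori correspond. This is possible because a bundle isomorphism can be changed by any element of $H^1(\Sigma,\partial\Sigma)$.

\emph{The surgeries.} Let $X$ be obtained from $X_0$ by four Luttinger surgeries. Two are those of Lemma~\ref{lem:BK}, in $M_2^\circ$. The third is on $\Pi_1$, along a curve $\theta$ which crosses the face of $S$ once. The fourth is on $\Pi_2=\{x_1=\frac34,\ y_1=\frac14\}$, along $b_2$. We use invariant neighbourhoods of $\Pi_1$ and $\Pi_2$.

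\emph{The fundamental group.} Let $G=\pi_1(X,o)$, and let $m_H,m_V,m_S\in G$ be the fibres of the three faces. Let $B\subseteq G$ be the image of the group of the surgered $M_2^\circ$. It contains the images of the groups of $O$ and of the faces of $H$ and $V$. By Lemma~\ref{lem:BK} it is generated by $a_2$ and $b_2$.

Define $\ell\in G$ by following a lift of the chosen segment, in the face of $S$, from $o$ to just before $\Pi_1$, and then going round an orbit. By equivariance, this is an orbit as seen from both the $S$ side and the $T$ side. An orbit of a circle action is central in the fundamental group of any connected invariant set.

Near the node $H\cap S$ we can join the segment to the circle defining $a_2$ inside $U$. The local fundamental group there is $\pi_1(O)$. So $\ell$ commutes with a conjugate of $a_2$ by an element $m_S^im_H^k$. But $m_H$ commutes with $a_2$ and $m_S$ commutes with $\ell$, because fibres are central in the faces. Hence $[\ell,a_2]=1$. The same argument at the node $T\cap V$ gives $[\ell,b_2]=1$. Therefore \emph{$\ell$ commutes with all of $B$}.

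Now consider the tori
\[
R_1=\{x_1=-2\delta,\ y_2-x_2=\tfrac12+\delta\},\qquad R_2=\{y_1=-2\delta,\ y_2-x_2=\delta\}.
\]
Both miss $S$, $T$, $\Pi_1$ and $\Pi_2$. The torus $R_1$ misses $V$ and meets $H$ transversely once. Based near the node $T\cap V$, it is spanned by the orbit $\ell$ and by the $y_1$-circle at $x_2=0$. This circle pushes into the face of $V$, so it represents an element of $B$. The commutator of the two loops is thus trivial, and it is conjugate to $m_H^{\pm1}$. So $m_H=1$.

Similarly, $R_2$ misses $H$ and meets $V$ once. Based near $H\cap S$, it is spanned by $\ell$ and by the $x_1$-circle at $y_2=0$, which pushes into the face of $H$. So $m_V=1$, and hence $m_S=1$. In the face of $S$, the preimage of a curve dual to the orbits is a torus which meets $\Pi_1$ once. The meridian of $\Pi_1$ is therefore a commutator with $m_S$, so it is trivial, and the surgery gives $\theta=1$.

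Let $M_i'$ be the closed manifold obtained from $M_i$ by the surgeries contained in it. Let $\Xi$ be the space obtained from $M_1'\sqcup M_2'$ by identifying $S$ with $T$, $H$ with $H'$, and $V$ with $V'$. Since all fibres die in $G$, van Kampen's theorem shows that $G$ is a quotient of $\pi_1(\Xi)/\langle\!\langle\theta\rangle\!\rangle$.

Identifying $S$ with $T$ adds one generator, $\theta$, to $\pi_1(M_1')$. Attaching $M_2'$ adds none, by Lemma~\ref{lem:BK}. So $G$ is a quotient of $\pi_1(M_1')$. This group is nilpotent, because $M_1'$ is a blow-up of a principal $T^2$-bundle over $T^2$. In $H_1(X)$, the surgeries kill $a_1$, $b_1$ and $b_2$, and the relation $2b_1=a_2+b_2$ from the gluing then kills $a_2$. A perfect nilpotent group is trivial, so $G=1$.

\emph{The spin structure.} The class $[S]+[T]=2(a_1+b_1)\wedge(a_2+b_2)$ is even in $H_2(T^4)$. Twist a spin structure of $T^4$ by a double cover branched along $S\cup T$. The meridian of the exceptional sphere links $S$ once, so the result extends to a spin structure on $M_1^\circ$. It is of bounding type on the meridians of $H$ and $V$, and of the other type on those of $S$ and $T$.

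Its restrictions to the faces of $S$ and $T$ therefore agree on the fibre. They also agree on the orbit, since $U$ is connected and the gluing is equivariant. Twisting by $z\in H^1(T^4;\Z/2)$ changes their difference on the remaining generator by $z(a_2+b_2)$, so we can make them agree. A spin structure of $M_2$ can be chosen to match on the other two faces. Each face occurs once around $O$, so the signs of the three isomorphisms can be chosen compatibly there. Thus $X_0$ is spin.

Collapsing the fibres maps $H_1(X_0)$ to the free abelian group
$\langle a_1,a_2,b_1,b_2,\theta\rangle/(2b_1-a_2-b_2)$,
and the four surgery curves map to a basis. So the spin structure can be changed independently on these curves, and one choice extends over $X$.

\emph{Conclusion.} The manifold $X$ is simply connected and spin, with $\chi(X)=4$. By Freedman's theorem \cite{Fre} it is homeomorphic to $S^2\times S^2$. It is symplectic, with $K^2=8$ and $K\cdot[\omega]>0$. So for the canonical spin$^c$ structure the small-perturbation chamber is Taubes's chamber, in which the invariant is $\pm1$ \cite{Tau}.
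\end{proof}

\begin{thebibliography}{MMRS22}

\bibitem[ADK03]{ADK} D.~Auroux, S.~K. Donaldson and L.~Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. \textbf{326} (2003).

\bibitem[AP10a]{AP1} A.~Akhmedov and B.~D. Park, \emph{Exotic smooth structures on small 4-manifolds with odd signatures}, Invent. Math. \textbf{181} (2010).

\bibitem[AP10b]{AP2} A.~Akhmedov and B.~D. Park, \emph{Exotic smooth structures on $S^2\times S^2$}, arXiv:1005.3346.

\bibitem[BCG17]{BCG} J.~Bodn\'ar, D.~Celoria and M.~Golla, \emph{A note on cobordisms of algebraic knots}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[BK08]{BK} S.~Baldridge and P.~Kirk, \emph{A symplectic manifold homeomorphic but not diffeomorphic to $\CP^2\#3\bCP$}, Geom. Topol. \textbf{12} (2008).

\bibitem[Don87]{Don} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987).

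\bibitem[FL01]{FL} P.~Feehan and T.~Leness, \emph{$PU(2)$ monopoles. II}, J. Reine Angew. Math. \textbf{538} (2001).

\bibitem[Fre82]{Fre} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[FS95]{FS95} R.~Fintushel and R.~Stern, \emph{Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995).

\bibitem[FS11]{FS11} R.~Fintushel and R.~Stern, \emph{Pinwheels and nullhomologous surgery on 4-manifolds with $b^+=1$}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem[Gom95]{Gom} R.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995).

\bibitem[Gor83]{Gor} C.~McA. Gordon, \emph{Dehn surgery and satellite knots}, Trans. Amer. Math. Soc. \textbf{275} (1983).

\bibitem[HL12]{HL} C.-I. Ho and T.-J. Li, \emph{Luttinger surgery and Kodaira dimension}, Asian J. Math. \textbf{16} (2012).

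\bibitem[HLW26]{HLW} He, Li and Wang, \emph{The Seiberg--Witten simple type conjecture}, arXiv:2612.19395.

\bibitem[Kaw81]{Kaw} T.~Kawasaki, \emph{The index of elliptic operators over $V$-manifolds}, Nagoya Math. J. \textbf{84} (1981).

\bibitem[KLT20]{KLT} \c{C}.~Kutluhan, Y.-J. Lee and C.~H. Taubes, \emph{$HF=HM$, I--V}, Geom. Topol. \textbf{24} (2020).

\bibitem[KM07]{KM} P.~Kronheimer and T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge Univ. Press, 2007.

\bibitem[Kos81]{Kos} U.~Koschorke, \emph{Vector fields and other vector bundle morphisms: a singularity approach}, Lecture Notes in Math. 847, Springer, 1981.

\bibitem[KPRT22]{KPRT} D.~Kasprowski, M.~Powell, A.~Ray and P.~Teichner, \emph{Embedding surfaces in 4-manifolds}, arXiv:2201.03961.

\bibitem[Kro05]{Kro} P.~Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. \textbf{70} (2005).

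\bibitem[LP25]{LP} T.~Lidman and L.~Piccirillo, \emph{Distinguishing closed 4-manifolds by slicing}, preprint, 2025.

\bibitem[LRS15]{LRS} A.~S. Levine, D.~Ruberman and S.~Strle, \emph{Nonorientable surfaces in homology cobordisms}, Geom. Topol. \textbf{19} (2015).

\bibitem[Mic07]{Mic} M.~Michalogiorgaki, \emph{Rational blow-down along Wahl type plumbing trees of spheres}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem[MMP20]{MMP} C.~Manolescu, M.~Marengon and L.~Piccirillo, \emph{Relative genus bounds in indefinite four-manifolds}, arXiv:2012.12270.

\bibitem[MMRS22]{MMRS} M.~Marengon, A.~N. Miller, A.~Ray and A.~I. Stipsicz, \emph{A note on surfaces in $\CP^2$ and $\CP^2\#\CP^2$}, arXiv:2210.12486.

\bibitem[Neu81]{Neu} W.~Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. \textbf{268} (1981).

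\bibitem[Nor69]{Nor} R.~A. Norman, \emph{Dehn's lemma for certain 4-manifolds}, Invent. Math. \textbf{7} (1969).

\bibitem[NQ26]{NQ} K.~Nakamura and Q.~Qin, \emph{Slicing in symplectic 4-manifolds}, arXiv:2612.32643.

\bibitem[NW15]{NW} Y.~Ni and Z.~Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. \textbf{706} (2015).

\bibitem[OS00]{OS00} P.~Ozsv\'ath and Z.~Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. \textbf{151} (2000).

\bibitem[OS03]{OS03} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

\bibitem[PT95]{PT} V.~Pidstrigach and A.~Tyurin, \emph{Localisation of Donaldson invariants along the Seiberg--Witten classes}, arXiv:dg-ga/9507004.

\bibitem[Suz69]{Suz} S.~Suzuki, \emph{Local knots of 2-spheres in 4-manifolds}, Proc. Japan Acad. \textbf{45} (1969).

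\bibitem[Sym98]{Sym} M.~Symington, \emph{A new symplectic surgery: the 3-fold sum}, Topology Appl. \textbf{88} (1998).

\bibitem[Tau94]{Tau} C.~H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994).

\bibitem[Uhl85]{Uhl} K.~Uhlenbeck, \emph{The Chern classes of Sobolev connections}, Comm. Math. Phys. \textbf{101} (1985).

\bibitem[Wu16]{Wu} Z.~Wu, \emph{A cabling formula for the $\nu^+$ invariant}, Proc. Amer. Math. Soc. \textbf{144} (2016).

\bibitem[Wue26]{Wue} B.~J. Wuebben, \emph{Toward an exotic $S^2\times S^2$ and an exotic $\CP^2\#\bCP$}, arXiv:2608.17267.

\bibitem[Zen12]{Zen} R.~Zentner, \emph{On higher rank instantons and the monopole cobordism program}, Q. J. Math. \textbf{63} (2012).

\end{thebibliography}
\end{document}
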